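\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\calL}{\mathcal L}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calN}{\mathcal N}
\newcommand{\A}{\mathsf a}
\newcommand{\C}{\mathsf c}
\newcommand{\bb}{\mathsf b}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

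\title[Motzkin paths and finite-range exclusion]{Random Motzkin paths and the steady state of finite-range exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\sloppy

\begin{abstract}
We prove that, near the triple point, the steady state of every finite-range asymmetric exclusion process with open boundaries is asymptotically equal in total variation to a marginal of a random Motzkin path. The asymmetry is fixed, and the model need not be exactly solvable. In particular, the stationary height function converges to the measure predicted by Barraquand and Le Doussal for the KPZ fixed point on an interval.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Model and main result}
An exclusion process on $\{1,\dots,N\}$ is a system of particles, at most one per site, in which a particle at $x$ jumps to a vacant site $y$ at rate $p(y-x)$. Its state is a sequence $\tau\in\Omega:=\{0,1\}^N$. We open the boundaries as in \citet{Lig75,Lig77}, by placing reservoirs of densities $\alpha,1-\beta\in(0,1)$ to the left and to the right of the interval. Put $\bar\tau_x=\tau_x$ for $1\le x\le N$, $\bar\tau_x=\alpha$ for $x\le0$, and $\bar\tau_x=1-\beta$ for $x>N$. The generator is
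\begin{equation}\label{eq:gen}
\calL F(\tau)=\sum_{x,y\in\Z}p(y-x)\,\bar\tau_x(1-\bar\tau_y)\big(F(\tau^{x\to y})-F(\tau)\big).
\end{equation}
Here $\tau^{x\to y}$ is obtained from $\tau$ by emptying $x$ and filling $y$; an operation at a site outside the interval is ignored.

\begin{assumption}\label{ass}
The function $p:\Z\to[0,\infty)$ does not depend on $N$ and $p(0)=0$. Its support is finite and generates the group $\Z$, and $\sum_z zp(z)>0$.
\end{assumption}

The chain is irreducible, and we denote its stationary law by $\mu_N$. For nearest-neighbor $p$ this law is given by a matrix product. For general $p$ no formula is known unless the two reservoirs have the same density. We study $\mu_N$ near the triple point $\alpha=\beta=1/2$ of the phase diagram. That is, we set $\rho_0=(1-\alpha)/\alpha$, $\rho_1=(1-\beta)/\beta$, and let $\alpha,\beta$ depend on $N$ so that
\begin{equation}\label{eq:window}
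\sqrt N(1-\rho_0)\to\C,\qquad \sqrt N(1-\rho_1)\to\A,\qquad \A,\C\in\R .
\end{equation}

We shall compare $\mu_N$ with the following explicit measure. Let $\nu$ be the uniform law on $\Omega$. For $\tau,\xi\in\Omega$ define
\begin{equation}\label{eq:gamma}
\gamma_x=\sum_{i=1}^x(\tau_i-\xi_i),\qquad m=\min_{0\le x\le N}\gamma_x,\qquad w=\rho_0^{-m}\rho_1^{\gamma_N-m}.
\end{equation}
Write $\EE_\xi$ for the average over $\xi$ with law $\nu$, and put
\begin{equation}\label{eq:g}
\mu_N^0(d\tau)=g(\tau)\nu(d\tau),\qquad g(\tau)=\frac{\EE_\xi[w]}{\mathfrak C_N},
\end{equation}
where $\mathfrak C_N$ is the normalizing constant. If $\rho_0\rho_1<1$, then $w/(1-\rho_0\rho_1)$ is the sum of $\rho_0^{n}\rho_1^{n+\gamma_N}$ over all initial altitudes $n$ for which $n+\gamma$ is nonnegative. So under the weight $w$, the path $\gamma$ is the increment process of the random Motzkin path of \citet{BW23}, with horizontal steps of weight $2$.

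The scaling limit of that path is a process $\eta^{(\A,\C)}$. The law of $\eta^{(\A,\C)}/\sqrt2$ has density proportional to
\begin{equation}\label{eq:eta}
\exp\Big((\A+\C)\min_{x\in[0,1]}W_x-\A W_1\Big)
\end{equation}
with respect to the law of a Brownian motion $W$ of variance $1/2$; see \citet[Section 4]{BW23} for $\A+\C>0$. We take \eqref{eq:eta} as the definition for all real $\A,\C$. The height function of a configuration $\tau$ is $h(x)=\sum_{i=1}^x(2\tau_i-1)$.

\begin{theorem}\label{thm:1}
Suppose that Assumption \ref{ass} and \eqref{eq:window} hold.
\begin{enumerate}[(i)]
\item The total variation distance between $\mu_N$ and $\mu_N^0$ tends to $0$ as $N\to\infty$.
\item Under $\mu_N$,
\begin{equation}\label{eq:limit}
\Big\{\frac{h(\lfloor Nx\rfloor)}{\sqrt N}\Big\}_{x\in[0,1]}\Rightarrow\Big\{\frac{\eta^{(\A,\C)}_x+B_x}{\sqrt2}\Big\}_{x\in[0,1]}
\end{equation}
in $D[0,1]$, where $B$ is a standard Brownian motion independent of $\eta^{(\A,\C)}$.
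\end{enumerate}
\end{theorem}

Thus no statistic of a single stationary configuration can, in the limit, distinguish between two choices of $p$. The proof also shows that the process forgets a typical initial configuration within a time of order $N^{3/2}$.

\begin{proposition}\label{prop:relax}
Under the assumptions of Theorem \ref{thm:1} there is a constant $C$ such that, for $\eps\in(0,1)$ and $\lambda=\eps N^{-3/2}$,
\[
\limsup_{N\to\infty}\ \sup_{|\phi|\le1}\ \mu_N\Big(\big|\lambda(\lambda-\calL)^{-1}\phi-\mu_N(\phi)\big|\Big)\le C\eps^{1/16}.
\]
\end{proposition}

\begin{remark}
The theorem covers both the fan region $\A+\C>0$ and the shock region $\A+\C<0$. If the support of $p$ does not generate $\Z$, the system splits into independent copies, to each of which the theorem applies. Our proof gives no rate of convergence. It does not cover fixed reservoir densities away from the triple point.
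\end{remark}

\subsection{Motivation}
\citet{BLD22} obtained the right-hand side of \eqref{eq:limit} as a large scale limit of the stationary measure of the open KPZ equation, which had been found by \citet{CK24}. They predicted that it describes the steady state of all models in the KPZ class on an interval. This prediction is the reason for the interest in $\eta^{(\A,\C)}$ in \citet{BW23}.

So far the prediction has been confirmed for exactly solvable models. For the nearest-neighbor process (open ASEP), \eqref{eq:limit} is due to \citet{BWW23} in the fan region and to \citet{WY24} in the shock region. The totally asymmetric case (open TASEP) was treated through path representations by \citet{DEL04} and \citet{BZ24}. \citet{SY26} recently obtained approximations of the open ASEP steady state in total variation. These works all start from an exact formula for the steady state. Without such a formula, one knows the law of large numbers \citep{Lig77,Bah12}, and convergence of the dynamics to the open KPZ equation for certain models whose asymmetry vanishes with $N$ \citep{Yan22}. To our knowledge, Theorem \ref{thm:1} is the first proof of the prediction, at fixed asymmetry, for models whose steady state is not explicitly known.

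The proof compares $\calL$ with the generator of open TASEP, for which $\mu_N^0$ is stationary. After a change of time, the difference of the two generators has zero drift, and hence satisfies a sector bound of the kind used by \citet{Var95}. On the line, this is how \citet{Set03} and \citet{QV07} transferred estimates from TASEP to finite-range processes. \citet{QS23} introduced the idea of using the comparison at the KPZ scale, with a gain that comes from two gradients being carried by different points. Our strategy is indebted to that idea, although we use no result of that paper.

The sector bound shows that the error of the comparison is at most of order one. To show that it vanishes, we use the fact that the gradient of $g$ is carried by the minimizers of the path $\gamma$. For TASEP these points behave as shocks. A perturbation made there produces two second-class particles, which form the bound state found by \citet{DJLS93} and soon meet again. We turn this into an estimate which says that slowly evolving functions have negligible gradient at the minimizers. A continuity argument then carries the estimate from TASEP to general $p$.

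Section \ref{sec:2} collects the matrix representations and the estimates on gradients. Section \ref{sec:3} derives Theorem \ref{thm:1} and Proposition \ref{prop:relax} from the key estimate, Proposition \ref{prop:key}, which is proved in Section \ref{sec:4}. The appendix contains a lemma on random walks.

\section{Matrix representations and gradient estimates}\label{sec:2}

By a change of time we assume that $\sum_z zp(z)=1$. Throughout, $N$ is large, and $c,C,K$ are positive constants that do not depend on $N$ and may change from line to line. We drop the index $N$ from $\mu_N$ and $\mu_N^0$. The oscillation of a function is denoted by $\osc=\max-\min$.

Let $\calL_0$ be the generator \eqref{eq:gen} of open TASEP, that is, with $p=\ind_{\{1\}}$ and the same $\alpha,\beta$. Put
\[
\Delta=\calL-\calL_0,\qquad \calL_z=\calL_0+z\Delta,\qquad R^z_\lambda=(\lambda-\calL_z)^{-1},\qquad R_\lambda=R^0_\lambda .
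\]
For $z\in[0,1]$, the operator $\calL_z$ is again of the form \eqref{eq:gen}.

\subsection{Matrix representation}
Consider the following matrices and vectors, indexed by $j\ge0$:
\[
\mathbf D=\sum_j\big(|j\rangle\langle j|+|j\rangle\langle j+1|\big),\quad \mathbf E=\mathbf D^T,\quad \mathbf A=|0\rangle\langle0|,\quad \langle W|=\sum_j\rho_0^j\langle j|,\quad |V\rangle=\sum_j\rho_1^j|j\rangle .
\]
They satisfy
\begin{equation}\label{eq:algebra}
\mathbf{DE}=\mathbf D+\mathbf E,\qquad \mathbf{DA}=\mathbf{AE}=\mathbf A,\qquad \alpha\langle W|\mathbf E=\langle W|,\qquad \beta\mathbf D|V\rangle=|V\rangle .
\end{equation}
The weight of a word in $\{0,1,2\}^N$ is obtained by replacing $0,1,2$ with $\mathbf E,\mathbf D,\mathbf A$ and placing the product between $\langle W|$ and $|V\rangle$. We use two known consequences of \eqref{eq:algebra}.

First, the weights of words in $\Omega$ are stationary for $\calL_0$ \citep{DEHP93}. For $\rho_0\rho_1<1$ they equal $2^N\EE_\xi[w]/(1-\rho_0\rho_1)$. The stationarity equations are rational in $\rho_0,\rho_1$, so $\mu^0$ is stationary for $\calL_0$ for all $\rho_0,\rho_1>0$.

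Second, the weights of words with exactly two letters $2$ are finite, and they are stationary for the following two-species chain \citep{DJLS93,Ari06}. The replacements $10\to01$, $12\to21$ and $20\to02$ of adjacent letters occur at rate $1$. A letter $0$ at site $1$ becomes $1$ at rate $\alpha$, and a letter $1$ at site $N$ becomes $0$ at rate $\beta$.

For a binary word $\omega$ of length $n\ge0$, build $\gamma_0,\dots,\gamma_n$ from $\omega$ and $\xi$ as in \eqref{eq:gamma}, and set
\[
Z^+_j(\omega)=\EE_\xi\big[\rho_1^{\gamma_n};\min\gamma\ge-j\big],\qquad
Z^-_j(\omega)=\EE_\xi\big[\rho_0^{-\gamma_n};\min\gamma\ge\gamma_n-j\big],
\]
and $Z^0(\omega)=\PP_\xi(\min\gamma\ge0,\ \gamma_n=0)$. The word that has the letter $2$ at sites $x<y$ and agrees with $\tau$ elsewhere has weight $2^{N-2}\pi_{x,y}(\tau)$, where
\begin{equation}\label{eq:pi}
\pi_{x,y}(\tau)=Z_0^-(\tau_1\cdots\tau_{x-1})\,Z^0(\tau_{x+1}\cdots\tau_{y-1})\,Z_0^+(\tau_{y+1}\cdots\tau_N).
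\end{equation}

By \eqref{eq:window} we have $|\log w|\le K\osc(\gamma)/\sqrt N$. Hence $c\le\mathfrak C_N\le C$ and
\begin{equation}\label{eq:gbound}
ce^{-K\osc(h)/\sqrt N}\le g\le Ce^{K\osc(h)/\sqrt N}.
\end{equation}
In particular, all moments of $g$ and $1/g$ under $\nu$ are bounded in $N$. Also, if $\tau,\tau'$ have height functions $h,h'$, then
\begin{equation}\label{eq:glip}
|\log g(\tau)-\log g(\tau')|\le CN^{-1/2}\max_x|h(x)-h'(x)|.
\end{equation}

\subsection{Gradients and minimizers}
Let $\nabla_{x,y}F$ be the change in $F$ when $\tau_x$ and $\tau_y$ are exchanged. Put $\nabla_x=\nabla_{x,x+1}$ for $1\le x<N$. Let $\nabla_0F$ and $\nabla_NF$ be the changes in $F$ when $\tau_1$, respectively $\tau_N$, is flipped. We write $\|\cdot\|$ for the norm of $L^2(\mu^0)$, and
\[
\|\nabla F\|^2=\sum_{x=0}^N\|\nabla_xF\|^2 .
\]
The next function is a softened indicator of the event that $x$ minimizes $\gamma$:
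\[
q_x(\tau)=\frac1{\mathfrak C_N}\EE_\xi\big[w\,2^{m-\gamma_x}\big],\qquad 0\le x\le N.
\]
It changes by a bounded factor when $x$ moves by one or when one letter of $\tau$ is flipped. We shall use this fact, and \eqref{eq:glip}, without comment whenever a configuration is modified at a bounded number of sites. The central quantity of the paper is the seminorm
\begin{equation}\label{eq:seminorm}
[F]=N^{1/4}\sum_{x=0}^N\nu\big(q_x|\nabla_xF|\big).
\end{equation}
For a family $e=(e_x)$ of functions on $\Omega$, put $\|e\|_*^2=N^{1/2}\sum_x\nu(e_x^2/g)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
N^{1/4}\sum_x\nu\big(|e_x||\nabla_xF|\big)\le\|e\|_*\|\nabla F\|.
\end{equation}
Let $I_N$ be the set of integers $x$ with $\log^2N\le x\le N-\log^2N$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}[(i)]
\item We have $\|q\|_*\le C$, and therefore $[F]\le C\|\nabla F\|$.
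\item For $1\le r<N$, we have $\|(\pi_{x,x+r})_x\|_*\le Cr^{-9/8}(N/(N-r))^{1/4}$.
\item For every $\eps>0$ there is $C_\eps$ such that, for large $N$,
\[
q_x\le C_\eps\ind_{\{x\in I_N\}}\pi_{x,x+1}+e_x\quad\text{with}\quad\|e\|_*\le\eps .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On the event $\gamma_x-m=i$ we have $w=(\rho_0\rho_1)^i\rho_0^{-\gamma_x}\rho_1^{\gamma_N-\gamma_x}$. Cutting the path at $x$ gives
\begin{equation}\label{eq:qsplit}
q_x\le C\sum_{j\ge0}(2/3)^jZ_j^-(\tau_1\cdots\tau_{x-1})\,Z_j^+(\tau_{x+2}\cdots\tau_N).
\end{equation}
Write the square of an average over $\xi$ as an average over two independent copies of $\xi$. Then Lemma \ref{lem:walk} shows that, for a uniform word of length $n\le N$,
\begin{equation}\label{eq:Znorm}
\EE\Big[(Z_j^\pm)^2e^{K\osc(h)/\sqrt N}\Big]\le\frac{C(1+j)^2}{(1+n)^{3/4}},\qquad
\EE\Big[(Z^0)^2e^{K\osc(h)/\sqrt N}\Big]\le\frac{C}{(1+n)^{9/4}} .
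\end{equation}
(The case of $Z^-$ reduces to that of $Z^+$ by reversing the words and exchanging $0$ with $1$.) The oscillation is subadditive under concatenation, so the bound on $1/g$ from \eqref{eq:gbound} factors over the subwords in \eqref{eq:pi} and \eqref{eq:qsplit}. Parts (i) and (ii) now follow from
\[
\sum_{x=0}^n(1+x)^{-3/4}(1+n-x)^{-3/4}\le C(1+n)^{-1/2}.
\]

For (iii), the same estimates show that the sites $x\notin I_N$ and the terms $j>j_0$ of \eqref{eq:qsplit} have total norm at most $\eps/2$ when $j_0$ and $N$ are large. Fix $j\le j_0$ and an integer $s$. Split $Z_j^+(\omega)$ according to whether $\xi_1+\dots+\xi_s\ge j$.

If this inequality holds, then $0\le\gamma_s+j\le\omega_1+\dots+\omega_s$. So we can change $\xi_1,\dots,\xi_s$ to make the path nondecreasing on $[0,s]$, with value $\gamma_s+j$ at time $s$. The new path is nonnegative, and the map is at most $2^s$ to one. Hence this part is at most $2^s\rho_1^{-j}Z_0^+(\omega)$.

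The opposite event has probability at most $(s+1)^j2^{-s}$. For large $N$ it contributes at most
\[
2(s+1)^j2^{-s}\,Z^+_{j+s}(\omega_{s+1}\omega_{s+2}\cdots).
\]
Split $Z_j^-$ in the same way. The product of the two main parts is bounded by a multiple of $\pi_{x,x+1}$. By \eqref{eq:Znorm}, the remaining terms have norm at most $C(j_0)(s+1)^{j_0+1}2^{-s}$, which is smaller than $\eps/2$ for large $s$.
\end{proof}

\subsection{Comparison of the generators}
For $z=0,1$, let
\[
\calD_z(F)=\tfrac12\mu^0\big(\calL_zF^2-2F\calL_zF\big).
\]
This is half the $\mu^0$-average of the squared jumps of $F$, weighted by the rates of $\calL_z$. By stationarity, $\calD_0(F)=-\mu^0(F\calL_0F)$.

\begin{lemma}\label{lem:forms}
For $z=0,1$ we have $c\|\nabla F\|^2\le\calD_z(F)\le C\|\nabla F\|^2$. Moreover, there is a bilinear form $\bb$ such that
\begin{align}
|\bb(k,F)|&\le C\|\nabla k\|\|\nabla F\|,\label{eq:b1}\\
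|\bb(F,F)-\calD_0(F)+\calD_1(F)|&\le CN^{-1/2}\|\nabla F\|^2,\label{eq:b2}\\
|\mu^0(k\Delta F)-\bb(k,F)|&\le CN^{-1/2}\big(\|k\|+\|\nabla k\|\big)\|\nabla F\|,\label{eq:b3}\\
|\mu^0(k\Delta F)-\bb(k,F)|&\le CN^{-3/4}\|k\|_\infty[F].\label{eq:b4}
\end{align}
\end{lemma}

\begin{proof}
Add a large but fixed number of sites at both ends of the interval. Fill them independently, with density $\alpha$ on the left and $1-\beta$ on the right. Let $\bar g$ be the density of the resulting extension of $\mu^0$ with respect to the uniform law $\bar\nu$. Put $L_{x,y}=\tau_x(1-\tau_y)\nabla_{x,y}$. For $F$ defined on $\Omega$, the function $\calL F$ is the average of $\sum_{x,y}p(y-x)L_{x,y}F$ over the added sites.

It follows that $\calD_1(F)$ is comparable to $\sum p(y-x)\bar\nu(\bar g(\nabla_{x,y}F)^2)$. By Assumption \ref{ass}, a transposition of neighbors is a product of boundedly many nearby transpositions $(x,y)$ with $p(y-x)>0$, and conversely. This gives the first assertion for $z=1$. The case $z=0$ is the same.

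An exchange across the bond $(y,y+1)$ does not change $\bar g$ unless $0\le y\le N$. For such $y$ it changes $\gamma_y$ by one and leaves the other values of $\gamma$ fixed, up to a common shift when $y=0$. It multiplies the integrand of $\bar g$ by $(\rho_0\rho_1)^{m-m'}$, where $m'$ is the new minimum. For $y=0$ and $y=N$ this uses the definitions of $\rho_0$ and $\rho_1$, the change in the weight of the added site being included. Now $m'\ne m$ only if $y$ is a minimizer, and if $\gamma_y$ is raised then $y$ must be the unique minimizer. Since $|\rho_0\rho_1-1|\le CN^{-1/2}$, we get
\begin{equation}\label{eq:gradg}
|\nabla_{y,y+1}\bar g|\le CN^{-1/2}q_y,\qquad \sum_y(1-\tau_y)\tau_{y+1}|\nabla_{y,y+1}\bar g|\le CN^{-1/2}\bar g .
\end{equation}

Next, define
\[
\Delta_x=\sum_{z>0}p(z)\Big(L_{x,x+z}-\sum_{y=x}^{x+z-1}L_{y,y+1}\Big)+\sum_{z<0}p(z)\Big(L_{x,x+z}+\sum_{y=x+z}^{x-1}L_{y,y+1}\Big).
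\]
Because the drift is $1$, the function $\Delta F$ is the average of $\sum_x\Delta_xF$ over the added sites. Let $E_x$ denote the average over all permutations of the block of sites within the range of $p$ from $x$. The adjoint of $L_{x,y}$ in $L^2(\bar\nu)$ maps $1$ to $\tau_y-\tau_x$. By telescoping, the adjoint of $\Delta_x$ maps $1$ to $0$. Since $\Delta_x$ commutes with multiplication by functions that are symmetric in the block, we have $\bar\nu(\varphi\Delta_xF)=0$ for every such function $\varphi$. Set
\[
\bb(k,F)=\sum_x\bar\nu\big((E_x\bar g)\,k\,\Delta_xF\big)=\sum_x\bar\nu\big((E_x\bar g)(k-E_xk)\,\Delta_xF\big).
\]
The second expression gives \eqref{eq:b1}. To get \eqref{eq:b2}, subtract $\frac12\bar\nu((E_x\bar g)\Delta_xF^2)=0$ from each term of the first expression, and use $E_x\bar g=(1+O(N^{-1/2}))\bar g$.

Finally,
\[
\mu^0(k\Delta F)-\bb(k,F)=\sum_x\bar\nu\big((\bar g-E_x\bar g)\,k\,\Delta_xF\big).
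\]
The difference $\bar g-E_x\bar g$ is a bounded combination of terms $\nabla_{y,y+1}\bar g(\tau')$. Here $y,y+1$ lie in the block, $\tau'$ is a permutation of $\tau$ within the block, and we may take $(\tau'_y,\tau'_{y+1})=(0,1)$. The first bound in \eqref{eq:gradg} gives \eqref{eq:b4}. The second bound, together with $k(\tau)^2\le2k(\tau')^2+2(k(\tau)-k(\tau'))^2$, gives
\[
\sum_x\bar\nu\big((\bar g-E_x\bar g)^2k^2/\bar g\big)\le CN^{-1}\big(\|k\|^2+\|\nabla k\|^2\big).
\]
Now \eqref{eq:b3} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:3}

The main step is to improve the bound $[F]\le C\|\nabla F\|$ for functions that evolve slowly under $\calL$.

\begin{proposition}\label{prop:key}
Suppose that $u_N:\Omega\to\R$ satisfy $\|u_N\|_\infty\le N$, $\sup_N\|\nabla u_N\|<\infty$ and $\|\calL u_N\|\to0$. Then $[u_N]\to0$.
\end{proposition}

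We defer the proof to Section \ref{sec:4}. Two further ingredients are proved in Sections \ref{sec:contig} and \ref{sec:tasep}.

\begin{lemma}\label{lem:contig}
We have $\|d\mu/d\mu^0\|\le C$.
\end{lemma}

\begin{lemma}\label{lem:tasep}
For $\lambda>0$ and $|F|\le1$, we have $\mu^0\big(|\lambda R_\lambda F-\mu^0(F)|\big)\le C(\lambda N^{3/2})^{1/4}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:1} and Proposition \ref{prop:relax}]
Let $\phi=\phi_N$ be any sequence of functions with $|\phi|\le1$. Fix $\eps\in(0,1)$ and put
\[
\lambda=\eps N^{-3/2},\qquad \Psi=\lambda R^1_\lambda\phi .
\]
Then $|\Psi|\le1$, $\calL\Psi=\lambda(\Psi-\phi)$ and $\mu(\Psi)=\mu(\phi)$. Taking $k=1$ in \eqref{eq:b1} and \eqref{eq:b4} gives
\begin{equation}\label{eq:mean}
|\mu^0(\calL F)|=|\mu^0(\Delta F)|\le CN^{-3/4}[F].
\end{equation}
We apply this to $F=\Psi^2$, noting that $[\Psi^2]\le2[\Psi]$, and obtain
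\[
c\|\nabla\Psi\|^2\le\calD_1(\Psi)\le2\lambda+CN^{-3/4}[\Psi].
\]
By Lemma \ref{lem:weights}(i), it follows that $\|\nabla\Psi\|\le CN^{-3/4}$. So Proposition \ref{prop:key} applies to $u_N=N^{3/4}\Psi$, and we conclude that
\begin{equation}\label{eq:Psi}
[\Psi]=o(N^{-3/4}),\qquad \|\nabla\Psi\|^2\le(C\eps+o(1))N^{-3/2}.
\end{equation}
By \eqref{eq:mean} with $F=\Psi$, we also have
\begin{equation}\label{eq:same}
\mu^0(\Psi)-\mu^0(\phi)=\lambda^{-1}\mu^0(\calL\Psi)\to0 .
\end{equation}

Next we show that $\Psi$ is nearly constant. Put $\kappa=\sqrt\eps N^{-3/2}$, so that
\[
\Psi-\kappa R_\kappa\Psi=R_\kappa(\Delta\Psi-\calL\Psi).
\]
Let $s$ be the sign of the left-hand side. Let $k$ be the image of $s$ under the adjoint of $R_\kappa$ in $L^2(\mu^0)$. This adjoint is the resolvent of the time-reversed TASEP, so $|k|\le1/\kappa$ and $\calD_0(k)\le\mu^0(ks)\le1/\kappa$. By \eqref{eq:b1}, \eqref{eq:b4} and \eqref{eq:Psi},
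\begin{align*}
\mu^0\big(|\Psi-\kappa R_\kappa\Psi|\big)&=\mu^0(k\Delta\Psi)-\mu^0(k\calL\Psi)\\
&\le C\kappa^{-1/2}\|\nabla\Psi\|+CN^{-3/4}\kappa^{-1}[\Psi]+2\lambda/\kappa\le C\eps^{1/4}+o(1).
\end{align*}
Combining this with Lemma \ref{lem:tasep} and \eqref{eq:same}, we get $\mu^0(|\Psi-\mu^0(\phi)|)\le C\eps^{1/8}+o(1)$. As $\Psi$ is bounded, Lemma \ref{lem:contig} and the Cauchy--Schwarz inequality give
\[
|\mu(\phi)-\mu^0(\phi)|\le\mu\big(|\Psi-\mu^0(\phi)|\big)\le C\eps^{1/16}+o(1).
\]
Since $\phi_N$ and $\eps$ are arbitrary, this proves part (i) and Proposition \ref{prop:relax}.

By part (i), it is enough to prove (ii) under $\mu^0$. Write $h(x)=\gamma_x+\gamma^+_x$, where $\gamma_x^+=\sum_{i\le x}(\tau_i+\xi_i-1)$. Under $\nu\otimes\nu$, the increments of $\gamma$ and $\gamma^+$ are uncorrelated and have variance $1/2$. By Donsker's theorem, the rescaled pair $(\gamma,\gamma^+)$ converges to two independent Brownian motions of variance $1/2$. The weight $w$ is bounded in $L^2$, and by \eqref{eq:window} it converges jointly with the pair to \eqref{eq:eta}. This proves \eqref{eq:limit}.
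\end{proof}

\subsection{Proof of Lemma \ref{lem:contig}}\label{sec:contig}
We use a symmetry of Gallavotti--Cohen type; compare \citet{LS99}. Put $\vartheta_x=1$ for $1\le x\le N$ and $\vartheta_x=\bar\tau_x/(1-\bar\tau_x)$ otherwise. Since $\sum_{x,y}p(y-x)(\bar\tau_y-\bar\tau_x)=1-\beta-\alpha$, the adjoint of $\calL$ in $L^2(\nu)$ is
\begin{equation}\label{eq:adjoint}
\calL^*k(\tau)=\sum_{x,y}p(x-y)\bar\tau_x(1-\bar\tau_y)\Big(\frac{\vartheta_y}{\vartheta_x}k(\tau^{x\to y})-k(\tau)\Big)+(1-\beta-\alpha)k(\tau).
\end{equation}
Consider the process with reflected rates $z\mapsto p(-z)$ and the same reservoirs. Let $Q_t^-$ and $Q_t^+$ be the net numbers of particles that it has delivered to the left and right reservoirs by time $t$. By \eqref{eq:adjoint}, the density $f_t=e^{t\calL^*}1$ is
\[
f_t(\tau)=e^{(1-\beta-\alpha)t}\,\EE_\tau\Big[\rho_0^{-Q^-_t}\rho_1^{Q^+_t}\Big].
\]

Run two copies of the reflected process with the same clocks, starting from configurations that differ at one site. They differ at a single site until this discrepancy leaves through a reservoir, and from then on they agree. So the weights $\rho_0^{-Q^-_t}\rho_1^{Q^+_t}$ of the upper and lower copies have ratio $1$, $1/\rho_0$ or $\rho_1$. Letting $t\to\infty$, we see that the logarithm of $f=d\mu/d\nu$ changes by at most $CN^{-1/2}$ when one letter is flipped. Since $\nu(\log f)\le0$, the bounded differences inequality gives $\nu(f^4)\le C$. Hence $\nu(f^2/g)\le C$ by \eqref{eq:gbound}. \qed

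\subsection{Proof of Lemma \ref{lem:tasep}}\label{sec:tasep}
This lemma is a weak form of the mixing estimates for open TASEP initiated by \citet{Sch23}. We give a direct proof that applies under \eqref{eq:window}. Like the arguments of \citet{GNS23}, it compares the currents of two systems.

Represent TASEP by a function $h$ on $\{0,\dots,N\}$ with increments $\pm1$. Attach to the points $0,1,\dots,N$ clocks of rates $\alpha,1,\dots,1,\beta$. When the clock at $x$ rings, apply the map $U_x$ that replaces $h(x)$ by $\max_{|y-x|=1}h(y)-1$. Then $h(N)$ decreases by $2$ at each exit of a particle. Let $Q_t$ be the number of exits by time $t$, and let $J$ be the stationary exit rate. For any two height functions,
\begin{equation}\label{eq:selfdual}
\max_y\,(U_xh+\hat h)(y)=\max_{y\ne x}\,(h+\hat h)(y)=\max_y\,(h+U_x\hat h)(y),
\end{equation}
because $\hat h(x)-1\le\hat h(x\pm1)$, and likewise for $h$. This is the familiar skew time reversibility of TASEP.

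Let $\hat h$ be the height function of a sample from $\mu^0$. Put $\Phi(h)=\EE\max(h+\hat h)$, and let $s_x(\tau)$ be the probability that $x$ is the unique maximizer of $h+\hat h$. By \eqref{eq:selfdual}, we can let the generator act on $\hat h$, whose increments are stationary. We get
\[
\calL_0\Phi=-2J,\qquad \Phi(U_xh)-\Phi(h)=-2s_x .
\]
So $\Phi(h_t)+2Jt$ is a martingale whose predictable bracket grows at rate at most $4\sum_xs_x^2$. Write $s_x^2$ using two independent copies of $\hat h$, and bound the three densities by \eqref{eq:gbound}. Lemma \ref{lem:walk}, applied on each side of $x$, gives
\[
\sum_x\mu^0(s_x^2)\le C\sum_x(1+x)^{-3/4}(1+N-x)^{-3/4}\le CN^{-1/2}.
\]
Also $|\Phi(h)-h(N)|\le\osc(h)+C\sqrt N$. Hence, for the stationary process and $t=\theta N^{3/2}$ with $\theta\ge1$,
\begin{equation}\label{eq:current}
\EE|Q_t-Jt|\le C\sqrt{\theta N}.
\end{equation}

Now add a clock of rate $N^{-1/2}$ at $0$, and mark with a prime the quantities for this faster TASEP. Its parameters also satisfy a condition of the form \eqref{eq:window}, so \eqref{eq:current} holds for it. We have $\calL_0'\Phi=-2J-2N^{-1/2}s_0$. Averaging over its stationary law $\mu^{0\prime}$ gives
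\[
J'-J=N^{-1/2}\mu^{0\prime}(s_0)\ge c/N,
\]
where the inequality follows from \eqref{eq:gbound} and \eqref{eq:meander}. Start both processes from the same sample of $\mu^0$. By \eqref{eq:gbound}, the density $d\mu^0/d\mu^{0\prime}$ is bounded in $L^2(\mu^{0\prime})$. So \eqref{eq:current}, Markov's inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cross}
\PP(Q'_t=Q_t)\le C\theta^{-1/4}.
\end{equation}

Let $\tau,\sigma$ be two copies of TASEP with the same clocks, and let $\tau'\ge\tau$ be the faster process started from the same configuration as $\tau$. We claim that every site with $\tau>\sigma$ lies to the right of every site with $\tau'>\tau$. Sites of the first kind are never created, and those of the second kind are created only at site $1$. If they are adjacent in the claimed order, then $\tau$ reads $01$ there and $\tau'$ reads $11$. So the clock between them moves neither $\tau$ nor $\tau'$, and the order cannot change. This proves the claim.

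If $Q_t'>Q_t$, then a site of the second kind has reached $N$, and from that time on $\tau\le\sigma$. Take the initial values of $\tau$ and $\sigma$ independent with law $\mu^0$. By \eqref{eq:cross} and symmetry, $\PP(\tau(t)\ne\sigma(t))\le C\theta^{-1/4}$. Therefore
\[
\mu^0\big(|e^{t\calL_0}F-\mu^0(F)|\big)\le C(tN^{-3/2})^{-1/4}.
\]
This bound is trivial for $t\le N^{3/2}$, so it holds for all $t>0$. Integrating it against $\lambda e^{-\lambda t}dt$ proves the lemma. \qed

\section{Proof of Proposition \ref{prop:key}}\label{sec:4}

We first show that the seminorm \eqref{eq:seminorm} is stable over short times, for every process $\calL_z$. We then show that TASEP makes it small over long times, and finally combine the two facts.

\subsection{Short times}

\begin{lemma}\label{lem:short}
There is a constant $\Lambda\ge1$ such that, for all $z\in[0,1]$ and all $F$,
\[
[R^z_\Lambda F]\le[F],\qquad \|\nabla R_\Lambda F\|\le\|\nabla F\|.
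\]
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:super}
\calL_z^*q_x\le Cq_x .
\end{equation}
Use \eqref{eq:adjoint} for the rates of $\calL_z$. There are boundedly many moves that involve a reservoir or change $\gamma_x$, and each changes $q_x$ by a bounded factor. For the other moves, look at the integrand of $q_x$, which is $\rho_1^{\gamma_N}2^{-\gamma_x}(2/(\rho_0\rho_1))^m$. It increases only if $m$ increases, and then by a bounded factor. A move changes $\gamma$ on an interval of bounded length, and it can increase $m$ only if this interval contains all minimizers. For each $\xi$ there are boundedly many such moves. This proves \eqref{eq:super}. Consequently, for $\varphi\ge0$ and $\Lambda>C$,
\begin{equation}\label{eq:L1}
\nu(q_xR^z_\Lambda\varphi)\le(\Lambda-C)^{-1}\nu(q_x\varphi).
\end{equation}

The operator $\nabla_x$ commutes with all terms of $\calL_z$ except the boundedly many that involve a site on which $\nabla_x$ acts. So
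\[
\nabla_x\calL_zH=\calL_z\nabla_xH+\mathcal C_xH,
\]
where $\mathcal C_xH(\tau)$ is a bounded combination of boundedly many terms $\nabla_yH(\tau')$. In these terms $|y-x|\le C$, and $\tau'$ agrees with $\tau$ outside distance $C$ from $x$. For $H=R_\Lambda^zF$ we obtain
\[
\nabla_xH=R^z_\Lambda(\nabla_xF+\mathcal C_xH).
\]
By \eqref{eq:L1}, $[H]\le(\Lambda-C)^{-1}([F]+C[H])$. When $z=0$, the operator $\Lambda R_\Lambda$ is a contraction of $L^2(\mu^0)$, so $\|\nabla H\|\le\Lambda^{-1}(\|\nabla F\|+C\|\nabla H\|)$. Both assertions follow for large $\Lambda$.
\end{proof}

\subsection{Long times for TASEP}

\begin{lemma}\label{lem:long}
Fix $\lambda\in(0,1)$. If $\|u\|_\infty\le N$, then
\[
N^{1/4}\sum_{x\in I_N}\nu\big(\pi_{x,x+1}|\nabla_x\lambda R_\lambda u|\big)\le\big(C\lambda^{1/8}+o(1)\big)\|\nabla u\|+o(1),
\]
where $C$ does not depend on $\lambda$ and the terms $o(1)$ tend to zero as $N\to\infty$.
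\end{lemma}

\begin{proof}
Run two copies of TASEP with the same clocks, starting from configurations that read $10$ and $01$ at $x,x+1$ and agree elsewhere. Mark the two sites $X<Y$ where the copies differ by the letter $2$. The resulting word evolves as the two-species chain of Section \ref{sec:2}. The one difference, before $X$ or $Y$ reaches an end of the interval, is that when $Y=X+1$ the copies coalesce at rate $1$. Kill the chain at coalescence, and also when $X=1$ or $Y=N$. Let $\mathcal A$ be the generator of the killed chain.

Each of $X,Y$ jumps at rate at most $2$. So for $x\in I_N$, the probability of reaching an end before an independent exponential time of rate $\lambda$ is smaller than any power of $1/N$. Since $\|u\|_\infty\le N$, this event contributes $o(1)$ to the sum in the lemma. Before the killing, the values of $u$ at the two copies differ by $|\nabla_{X,Y}u|$.

Regard $\pi$ from \eqref{eq:pi} as a function of the word. Put $\delta=\log(1+\lambda/4)$ and $\tilde\pi=e^{-\delta(Y-X-1)}\pi$. We claim that
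\begin{equation}\label{eq:pair}
(\lambda-\mathcal A^T)\tilde\pi\ge\ind_{\{Y=X+1\}}\pi .
\end{equation}
Indeed, $\pi$ is stationary for the chain without killing. Killing at the ends only removes inflow, and coalescence contributes the right-hand side of \eqref{eq:pair}. It remains to account for the factor $e^{-\delta(Y-X-1)}$, which changes only when a letter $2$ moves. At most four such moves lead to a given word. Each of them starts from a word of no larger weight, because $\mathbf{DA}=\mathbf A\le\mathbf{AD}$ and $\mathbf{AE}=\mathbf A\le\mathbf{EA}$ entrywise. So the additional inflow is at most $4(e^\delta-1)\tilde\pi=\lambda\tilde\pi$. This proves \eqref{eq:pair}.

The matrix $(\lambda-\mathcal A^T)^{-1}$ has nonnegative entries. By \eqref{eq:pair}, the discounted occupation measure of the killed chain started from the measure $\ind_{\{Y=X+1\}}\pi$ is therefore at most $\tilde\pi$. Hence
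\begin{equation}\label{eq:occ}
N^{1/4}\sum_{x\in I_N}\nu\big(\pi_{x,x+1}|\nabla_x\lambda R_\lambda u|\big)
\le\lambda\sum_{r=1}^{N-1}e^{-\delta(r-1)}N^{1/4}\sum_x\nu\big(\pi_{x,x+r}|\nabla_{x,x+r}u|\big)+o(1).
\end{equation}

The transposition $(x,x+r)$ is a product of $2r-1$ transpositions of neighbors. Along the standard such product, the height function stays within a bounded distance of its initial value, so $g$ changes by a bounded factor by \eqref{eq:glip}. This gives
\[
\sum_x\|\nabla_{x,x+r}u\|^2\le Cr^2\|\nabla u\|^2 .
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:weights}(ii), the main term in \eqref{eq:occ} is at most
\[
C\lambda\sum_{r=1}^{N-1}e^{-\delta(r-1)}r^{-1/8}\Big(\frac N{N-r}\Big)^{1/4}\|\nabla u\|\le\big(C\lambda^{1/8}+o(1)\big)\|\nabla u\|.\qedhere
\]
\end{proof}

\subsection{From TASEP to general jump rates}
Suppose that Proposition \ref{prop:key} fails. Choose a free ultrafilter on the positive integers along which $[u_N]$ has a positive limit. In this subsection all limits in $N$ are taken along this ultrafilter.

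Let $\calH$ be the space of sequences $F=(F_N)$ with $\sup_N\|\nabla F_N\|<\infty$, modulo those with $\lim\|\nabla F_N\|=0$. With the norm $\|\nabla F\|:=\lim\|\nabla F_N\|$, it is an ultraproduct of Hilbert spaces and hence a Hilbert space. The forms $\bb,\calD_0,\calD_1$ and the seminorm $[\,\cdot\,]$ pass to the limit and are continuous on $\calH$. By Lemma \ref{lem:forms}, the forms $\calD_0$ and $\calD_1$ are coercive, and
\begin{equation}\label{eq:bdiag}
\bb(F,F)=\calD_0(F)-\calD_1(F),\qquad F\in\calH .
\end{equation}
Let $\calN$ be the closed subspace $\{F\in\calH:[F]=0\}$. We obtain a contradiction by showing that $u=(u_N)$ belongs to $\calN$.

\smallskip\noindent\emph{Step 1. The operators $T_\lambda$.}
If $H=R_\lambda k$, then $\lambda\|H\|^2+\calD_0(H)=\mu^0(Hk)$. In particular,
\begin{equation}\label{eq:smooth}
\|\nabla R_\lambda k\|\le C\lambda^{-1/2}\|k\|.
\end{equation}
Put $T_\lambda=R_\lambda\Delta$, and take $k=\Delta F$ in the same identity. By \eqref{eq:b1} and \eqref{eq:b3}, for fixed $\lambda$ and large $N$,
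\begin{equation}\label{eq:Tbound}
\lambda\|T_\lambda F_N\|^2+\|\nabla T_\lambda F_N\|^2\le C\|\nabla F_N\|^2,
\end{equation}
with $C$ independent of $\lambda$. So the operators $T_\lambda$ act on $\calH$ and are uniformly bounded. The error term in \eqref{eq:b3} vanishes in the limit, and therefore
\begin{equation}\label{eq:accr}
\calD_0(T_\lambda F)\le\bb(T_\lambda F,F),\qquad F\in\calH .
\end{equation}
By Lemma \ref{lem:short}, $R_\Lambda$ is also a bounded operator on $\calH$.

\smallskip\noindent\emph{Step 2. An invariant subspace.}
Define the closed subspace
\[
\calN_0=\{F\in\calH:\ T_\Lambda^nF\in\calN\text{ for all }n\ge0\}\subset\calN .
\]
It is invariant under $T_\Lambda$. We claim that
\begin{equation}\label{eq:RN}
R_\Lambda\calN\subset\calN_0 .
\end{equation}
Let $F\in\calN$. The identity $R^z_\Lambda=R_\Lambda+zT_\Lambda R_\Lambda^z$ and \eqref{eq:Tbound} give, for all small $z>0$,
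\[
R^z_\Lambda F=\sum_{n\ge0}z^nT_\Lambda^nR_\Lambda F\quad\text{in }\calH .
\]
The left-hand side lies in $\calN$ by Lemma \ref{lem:short}. Hence so does every coefficient of the series, which proves \eqref{eq:RN}.

In particular, $\calN_0$ is invariant under $R_\Lambda$. For $0<\lambda\le\Lambda$, the resolvent expansion gives
\[
T_\lambda F=\sum_{n\ge0}(\Lambda-\lambda)^nR_\Lambda^nT_\Lambda F .
\]
This series converges in $\calH$, by \eqref{eq:smooth}, \eqref{eq:Tbound} and the fact that $\Lambda R_\Lambda$ is a contraction of $L^2(\mu^0)$. So $\calN_0$ is invariant under every $T_\lambda$ with $0<\lambda\le\Lambda$.

\smallskip\noindent\emph{Step 3. The limit $\lambda\downarrow0$.}
Let $u^\lambda=(\lambda R_\lambda u_N)$. For each $N$,
\[
u_N=\lambda R_\lambda u_N+T_\lambda u_N-R_\lambda\calL u_N .
\]
The last term vanishes in $\calH$, by \eqref{eq:smooth} and the assumption $\|\calL u_N\|\to0$. Thus
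\[
u^\lambda=u-T_\lambda u\quad\text{in }\calH,
\]
and $\|\nabla u^\lambda\|$ is bounded uniformly in $\lambda$. Lemma \ref{lem:weights}(iii), \eqref{eq:CS} and Lemma \ref{lem:long} now give $[u^\lambda]\le C\eps+C_\eps\lambda^{1/8}$ for every $\eps>0$, after enlarging $C_\eps$. Hence $[u^\lambda]\to0$ as $\lambda\downarrow0$.

Let $T$ be a cluster point of $T_\lambda$ as $\lambda\downarrow0$, in the weak operator topology. Closed subspaces are weakly closed, so $\calN_0$ is invariant under $T$. Since $\calD_0$ is weakly lower semicontinuous, $T$ satisfies \eqref{eq:accr}. The element $u^0=u-Tu$ is a weak cluster point of $u^\lambda$. Since $[\,\cdot\,]$ is weakly lower semicontinuous, $u^0\in\calN$. Moreover,
\[
\Lambda R_\Lambda u^\lambda-u^\lambda=\lambda R_\Lambda(u^\lambda-u)\to0\quad\text{in }\calH .
\]
So $u^0=\Lambda R_\Lambda u^0$, and \eqref{eq:RN} shows that $u^0\in\calN_0$.

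\smallskip\noindent\emph{Step 4. Inversion of $1-T$.}
Let $z\in[0,1]$ and $F\in\calH$. Put $H=TF$ and $F_0=F-zH$. By \eqref{eq:accr} for $T$ and \eqref{eq:bdiag},
\[
(1-z)\calD_0(H)+z\calD_1(H)=\calD_0(H)-z\bb(H,H)\le\bb(H,F_0).
\]
The left-hand side is at least $c\|\nabla H\|^2$. It follows that $\|\nabla H\|\le C\|\nabla F_0\|$, and hence
\[
\|\nabla F\|\le C\|\nabla(1-zT)F\|\quad\text{for all }z\in[0,1].
\]
In particular, $1-T$ is injective on $\calH$. The restrictions of the operators $1-zT$ to $\calN_0$ are uniformly bounded below, and the one with $z=0$ is onto. By the method of continuity, $1-T$ maps $\calN_0$ onto $\calN_0$. Since $(1-T)u=u^0\in\calN_0$, we conclude that $u\in\calN_0\subset\calN$. This is the desired contradiction. \qed

\appendix
\section{Auxiliary estimates}

Let $\tau,\xi,\xi'$ be independent uniform binary words of length $n$. Build $\gamma$ from $(\tau,\xi)$ and $\gamma'$ from $(\tau,\xi')$ as in \eqref{eq:gamma}. Let $O$ be the sum of the oscillations of the height functions of the three words. Put $S_j(n)=\{\gamma_i\ge-j\text{ and }\gamma'_i\ge-j\text{ for all }i\le n\}$.

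\begin{lemma}\label{lem:walk}
For every $K$ there is $C$ such that, for $0\le n\le N$ and $j\ge0$,
\begin{align}
\EE\big[e^{KO/\sqrt N};S_j(n)\big]&\le C(1+j)^2(1+n)^{-3/4},\label{eq:A1}\\
\EE\big[e^{KO/\sqrt N};S_0(n),\ \gamma_n=\gamma_n'=0\big]&\le C(1+n)^{-9/4}.\label{eq:A2}
\end{align}
Moreover, there are $c,C>0$ such that, for $n\ge1$,
\begin{equation}\label{eq:meander}
\PP\big(\gamma_i>0\text{ for }1\le i\le n,\ O\le C\sqrt n\big)\ge cn^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We use the following case of \cit[Theorem 1]{DW15}. A planar random walk with bounded centered steps and identity covariance, started inside a wedge of angle $\theta<\pi$, stays in the wedge for $n$ steps with probability $O(n^{-\pi/(2\theta)})$. The coordinates of $(\gamma,\gamma')$ have correlation $1/2$. The linear map that normalizes the covariance takes the quadrant to a wedge of angle $2\pi/3$. Hence $\PP(S_0(n))\le C(1+n)^{-3/4}$.

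Let $j\ge1$ and $s=j^2$. By the reflection principle,
\[
\PP\big(\gamma\ge0\text{ on }[0,s],\ \gamma_s\ge j\big)=\PP\big(\gamma_s\in\{j,j+1\}\big)\ge c/j .
\]
Given $\tau$, the walks $\gamma$ and $\gamma'$ are independent with the same law. By Jensen's inequality, both satisfy this event with probability at least $c^2/j^2$. The Markov property at time $s$ gives $\PP(S_0(n+s))\ge c^2j^{-2}\PP(S_j(n))$. So
\[
\PP(S_j(n))\le C(1+j)^2(1+n)^{-3/4}.
\]

To insert the exponential weight, take $n\ge1$ and let $O_i$ be the sum of the three oscillations over the steps with index in $(n2^{-i-1},n2^{-i}]$. If $O>y\sqrt n$, then $O_i>cy2^{-i/4}\sqrt n$ for some $i\ge0$. By Hoeffding's maximal inequality, the latter event has probability at most $C\exp(-cy^22^{i/2})$. It is independent of $S_j(\lfloor n2^{-i-1}\rfloor)$. Hence, for $y\ge1$,
\[
\PP\big(S_j(n),\ O>y\sqrt n\big)\le C(1+j)^2n^{-3/4}\sum_{i\ge0}2^{3i/4}e^{-cy^22^{i/2}}\le C(1+j)^2n^{-3/4}e^{-cy^2}.
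\]
This proves \eqref{eq:A1}. The same argument for the single walk $\gamma$ bounds the probability that it stays positive and $O>y\sqrt n$ by $Cn^{-1/2}e^{-cy^2}$. The probability that it stays positive is at least $cn^{-1/2}$, so \eqref{eq:meander} follows.

For \eqref{eq:A2}, divide the steps into three nearly equal parts. The first part, and the last part read backwards, must each stay in a quadrant. Given these two parts, the displacement over the middle part is prescribed, which has probability at most $C/(1+n)$ by the local limit theorem. So the event in \eqref{eq:A2} has probability at most $C(1+n)^{-5/2}$. H\"older's inequality with exponents $10$ and $10/9$ gives \eqref{eq:A2}.
\end{proof}

\end{document}
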